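\documentclass[11pt]{amsart}

\usepackage{enumerate}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1\right\|}
\DeclareMathOperator{\dive}{div}

\begin{document}

\pagestyle{headings}

\title[Leray's self-similar singularities in high dimensions]{Leray's self-similar singularities with locally finite energy exist in dimensions eight and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 8$ we construct infinitely many backward self-similar solutions of the unforced Navier--Stokes equations in $\R^n$ with smooth profiles and finite local energy. Thus Tsai's nonexistence theorem fails in these dimensions. The solutions continue through the blow-up time as suitable weak solutions. We also show that Tsai's theorem remains true for $n=4$.
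\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 3$. In the absence of external forces, the velocity $u(x,t)\in\R^n$ and the pressure $p(x,t)\in\R$ of an incompressible fluid of viscosity $\nu>0$ filling $\R^n$ obey the Navier--Stokes equations
\begin{equation}\label{NSE}
u_t-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dive u=0.
\end{equation}
Leray \cite{Leray34} observed that a singularity at a time $T$ would result from any nonzero solution of the form
\begin{equation}\label{LS}
u(x,t)=\lambda U(\lambda x),\qquad p(x,t)=\lambda^2P(\lambda x),\qquad \lambda=\frac{1}{\sqrt{2a(T-t)}},
\end{equation}
where $a>0$ and $t<T$. For such a pair, \eqref{NSE} reduces to the system
\begin{equation}\label{SNSE}
-\nu\Delta U+aU+a(y\cdot\nabla)U+(U\cdot\nabla)U+\nabla P=0,\qquad \dive U=0 .
\end{equation}
Gradients of harmonic functions solve \eqref{SNSE}, so the question has content only in a class that excludes them. The class natural to the regularity theory of Caffarelli, Kohn, and Nirenberg \cite{CKN82} is given by the {\it local} energy condition
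\begin{equation}\label{LE}
\sup_{T-1<t<T}\int_{B_1}|u(x,t)|^2dx+\int_{T-1}^T\int_{B_1}|\nabla u|^2dxdt<+\infty ,
\end{equation}
where $B_r$ is the ball of radius $r$ about the origin.

For $n=3$ the answer is negative. Ne\v{c}as, R\r{u}\v{z}i\v{c}ka, and \v{S}ver\'ak \cite{NRS96} excluded profiles in $L^3(\R^3)$, and Tsai then settled the local problem.

\begin{thm}[Tsai \cite{Tsai98}]\label{Tsai}
Let $n=3$. The only weak solution of \eqref{NSE} that has the form \eqref{LS} and obeys \eqref{LE} is $u\equiv0$.
\end{thm}

Guevara and Phuc \cite{GP18} deduced from Theorem \ref{Tsai} that a profile vanishes if, with $n=3$ and some $\gamma\in(0,3]$,
\begin{equation}\label{GP}
\int_{B}{\bf I}_1(\chi_B|U|^2)^2dy\leq C\,r^{n-\gamma}
\end{equation}
for every ball $B$, where $r$ is the radius of $B$ and ${\bf I}_1$ is the Riesz potential of order one. This covers $U\in L^{q,\infty}(\R^3)$ for $12/5<q<6$. The range was enlarged by Chae and Wolf \cite{CW17}, by Jiu, Wang, and Wei \cite{JWW20}, and by Zhang and Zhao \cite{ZZ26}, who reach all $q\in(1,\infty)$. Pineau and Vicol \cite{PV26} excluded profiles of size $O(|y|^{-1})$ that rotate very slowly or very fast. Singularities of other kinds have recently been announced in three dimensions: by OpenAI \cite{OAI26} in the presence of a smooth force, and by Alp\"oge and Buckmaster through a discretely self-similar profile (see \cite[Section 1.3]{LR26}). Neither has the form \eqref{LS}.

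The nonexistence theorems go back to a differential inequality for the head pressure $\Pi=\frac12|U|^2+P+a\,y\cdot U$. That inequality holds in every dimension, and one might expect the same of Theorem \ref{Tsai}. Our main result shows otherwise.

\begin{thm}\label{main}
Let $n\geq8$ and $\nu,a>0$. Then \eqref{SNSE} has infinitely many solutions $(U,P)\in C^\infty(\R^n)$ for which the function $u$ in \eqref{LS} satisfies \eqref{LE} and becomes singular at time $T$.
\end{thm}

To our knowledge these are the first singular solutions of Leray's form in the whole space, in any dimension, that have a smooth profile and finite local energy. Theorem \ref{main} is a consequence of the next, more precise, statement. The substitution $U\mapsto \kappa_1U(\kappa_2\,\cdot)$ changes $\nu$ and $a$ at will, so from now on $\nu=1$ and $a=\frac12$ in \eqref{NSE}--\eqref{SNSE}. For $n\geq8$ we write
$$x=(x_1,x',x'')\in\R\times\R^7\times\R^{n-8},\qquad d=d(x,t)=(|x'|^2+|t-T|)^{\frac12}.$$

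\begin{thm}\label{precise}
Let $n\geq 8$. There is a sequence of smooth solutions $(U,P)$ of \eqref{SNSE}, along which $\partial_1U_1(0)\to-\infty$, such that each of the corresponding pairs \eqref{LS} extends to $\R^n\times\R$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item The pair $(u,p)$ is smooth for $t\neq T$, and
\begin{equation}\label{bounds}
|u|\leq C\,\frac{|x_1|+d}{d^2},\qquad |\nabla u|\leq C\,\frac{|x_1|+d}{d^3},\qquad |p|\leq\frac{C}{d^2}.
\end{equation}
\item The map $t\mapsto u(\cdot,t)$ is continuous from $\R$ into $W^{1,2}_{\rm loc}(\R^n)$, and into $L^q_{\rm loc}(\R^n)$ for $1\leq q<\frac72$.
\item The pair $(u,p)$ solves \eqref{NSE} in the sense of distributions in $\R^n\times\R$, and it satisfies there the local energy equality
$$\partial_t|u|^2-\Delta|u|^2+2|\nabla u|^2+\dive\big((|u|^2+2p)u\big)=0 .$$
\item The points near which $u$ is not bounded are exactly those with $x'=0$ and $t=T$.
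\end{enumerate}
\end{thm}

Property (ii) is stronger than \eqref{LE}, since even the local enstrophy stays bounded. Hence Theorem \ref{precise} implies Theorem \ref{main}. No external strain is hidden in these solutions. Indeed, \eqref{bounds} gives
$$\int_{B_R}\big(|U|^q+|P|^{\frac q2}\big)dy\leq C\,R^{n-q},\qquad 1\leq q<\tfrac72,$$
so that on average $U$ decays at the scale invariant rate $|y|^{-1}$. For $n=8$, the choice $q=16/5$ and the Hardy--Littlewood--Sobolev inequality show that \eqref{GP} holds with $\gamma=2$ on all balls centered at the origin.

The profiles do, however, grow linearly along the $y_1$-axis, and their total energy is infinite. Some growth of this order is unavoidable.

\begin{thm}\label{Liouville}
Let $n\geq4$, $q>3$, and $q\geq n/2$. If $(U,P)$ is a smooth solution of \eqref{SNSE} and
\begin{equation}\label{sublinear}
\norm{U}_{L^q(B_1(y))}=o(|y|)\qquad{\rm as~}|y|\to\infty,
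\end{equation}
then $U$ is constant.
\end{thm}

For $n=3$, a criterion on unit balls that involves also the vorticity, with growth $o(|y|^{1/2})$, is due to Chae and Wolf \cite{CW17}. In low dimensions, local bounds on $u$ force \eqref{sublinear}.

\begin{cor}\label{low}
Let $n\geq 4$, let $(U,P)$ be a smooth solution of \eqref{SNSE}, and let $u$ be given by \eqref{LS}. Then $u\equiv0$ in each of the following cases:
\begin{enumerate}[{\rm (a)}]
\item $n=4$ and \eqref{LE} holds;
\item $u\in L^\infty(T-1,T;L^q(B_1))$ for some finite $q>\max\{3,n/2\}$.
\end{enumerate}
\end{cor}

To see this, put $T-t=R^{-2}$. In case (b) we get $\norm{U}_{L^q(B_R)}\leq CR^{n/q-1}=o(R)$. In case (a), set $E(R)=\int_{B_R}|\nabla U|^2dy$. Then \eqref{LE} says that $\norm{U}_{L^2(B_R)}\leq CR$ and $\int_1^\infty E(R)R^{-3}dR<+\infty$. As $E$ is nondecreasing, $E(R)=o(R^2)$, and Sobolev's inequality gives $\norm{U}_{L^4(B_R)}=o(R)$. In both cases $U$ is constant by Theorem \ref{Liouville}, and the bounds on $B_R$ make the constant zero.

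Thus Theorem \ref{Tsai} holds for $n=4$ and fails for $n\geq8$. We do not know what happens for $n=5,6,7$. In the class (b) with $3<q<\frac72$ only $n=7$ is left open. Our construction gives no information on blow-up from decaying data.

We now describe the proof of Theorem \ref{precise}. We take $U_1=-y_1g(|y'|)$ and a pressure independent of $y_1$. Flows that are linear in some of the variables have a long history as examples of blow-up with infinite energy; see \cite{GFD99,OG00,Con00}, and \cite{NOZ02} for higher dimensions. The function $g$ then solves the profile equation of $f_t=\Delta f+f^2$ in $\R^7$, with an extra nonlocal drift due to incompressibility. Without the drift, nonconstant bounded profiles do not exist in $\R^k$ for $k\leq 6$ \cite{GK85}, while just above the Sobolev exponent they can be found by shooting and counting oscillations \cite{Troy87,Lepin88,BQ89}. We follow that strategy. The idea of continuing a backward profile by a forward one also comes from the semilinear heat equation \cite{GV97}. A model of \eqref{NSE} whose self-similar singularities depend on the dimension was studied in \cite{PS03}.

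The drift causes two difficulties. First, it raises the order of the equation to three, so that Sturm's theory no longer controls the number of oscillations. We replace it by an invariant cone (Lemma \ref{cone}). Second, it lowers the effective dimension towards the critical value six and destroys the monotonicity of the usual energy. We overcome this with an explicit trapping region (Lemma \ref{trap}). Theorem \ref{precise} is proved in Section \ref{sec4} and Theorem \ref{Liouville} in Section \ref{sec5}.

\section{Preliminaries}

We write $B_r(y)$ for the open ball with center $y$ and radius $r$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. The letter $C$ stands for positive constants, which may depend on the solution at hand.

It is convenient to fix the amplitude of the profile and to vary instead the constant in Leray's system. For $\eps\in\R$ consider the problem
\begin{equation}\label{ODE}
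\left\{\begin{array}{l}
\displaystyle g''+\Big(\frac6\rho-\frac{\eps\rho}2-v\Big)g'-\eps g+g^2=0,\qquad g(0)=1,\quad g'(0)=0,\\[2mm]
\displaystyle v(\rho)=\rho^{-6}\int_0^\rho\sigma^6g(\sigma)d\sigma .
\end{array}\right.
\end{equation}
The differential equation can also be written as
\begin{equation}\label{M}
(Mg')'=Mg(\eps-g),\qquad M(\rho)=\rho^6\exp\Big(-\frac{\eps\rho^2}4-\int_0^\rho v\,d\sigma\Big).
\end{equation}

\begin{lemma}\label{local}
Problem \eqref{ODE} has a unique solution, which exists as long as $g$ stays bounded. The functions $g(|z|)$ and $v(|z|)/|z|$ are smooth in $z\in\R^7$ where defined. Moreover, $g$, $g'/\rho$, and $v/\rho$ are jointly continuous in $(\rho,\eps)$ up to $\rho=0$, where $g'/\rho=(\eps-1)/7$.
\end{lemma}

\begin{proof}
In terms of $k=g'/\rho$ and $h=v/\rho$ the problem reads
$$g(\rho)=1+\int_0^\rho\sigma k(\sigma)d\sigma,\qquad h(\rho)=\int_0^1s^6g(s\rho)ds,\qquad k(\rho)=\int_0^1s^6F(s\rho)ds,$$
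with $F=\eps g-g^2+(\eps/2+h)\rho^2k$. For small $\delta$ this is a contraction for $k$ on a ball of $C[0,\delta]$, locally uniformly in $\eps$. For $\rho\geq\delta$ we have a regular system for $(g,g',v)$, and by \eqref{M} a bound on $g$ controls $v$ and $g'$ on bounded intervals. Finally, as functions of $z$ we have $\Delta g=\eps g-g^2+(\eps/2+h)z\cdot\nabla g$, where $h$ is as regular as $g$. Smoothness follows by elliptic regularity.
\end{proof}

\begin{lemma}\label{ansatz}
Suppose that the solution of \eqref{ODE} exists on $[0,\infty)$. For $n\geq 8$, $c\in\R$, and $\rho=|y'|$, put
\begin{equation}\label{UP}
U=\Big(-y_1g(\rho),\ v(\rho)\frac{y'}{\rho},\ 0\Big),\qquad P=g-\frac{v^2}2-\frac\eps2\Big(\rho v-\frac c5\Big).
\end{equation}
Then $(U,P)$ is smooth in $\R^n$ and
\begin{equation}\label{Seps}
-\Delta U+\frac\eps2\big(U+(y\cdot\nabla)U\big)+(U\cdot\nabla)U+\nabla P=0,\qquad\dive U=0 .
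\end{equation}
Consequently, with $\lambda=(\eps(T-t))^{-1/2}$, the pair $\lambda U(\lambda x)$, $\lambda^2P(\lambda x)$ solves \eqref{NSE} wherever $\eps(T-t)>0$.
\end{lemma}

\begin{proof}
We have $\dive U=-g+v'+6v/\rho=0$. The first component of the left side of \eqref{Seps} equals $y_1$ times the left side of the differential equation in \eqref{ODE}. The field $vy'/\rho$ is a gradient with divergence $g$, so its Laplacian is $g'y'/\rho$. Hence the next seven components reduce to $-g'+\frac\eps2(\rho v)'+vv'+P'=0$, which holds by the choice of $P$. The last assertion follows from $\lambda_t=\eps\lambda^3/2$.
\end{proof}

Thus $\eps>0$ gives backward self-similar solutions, $\eps<0$ forward ones, and $\eps=0$ a stationary one. We shall mostly work with the scale invariant quantities
$$G=\rho^2g,\qquad V=\rho v .$$
They are regarded as functions of $\rho$ or of $\tau=\log\rho$, and a dot denotes $d/d\tau$. Then \eqref{ODE} becomes
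\begin{equation}\label{EF}
\ddot G+b\,\dot G+G(G+2V-6)=0,\qquad \dot V=G-5V,\qquad b=1-V-\frac{\eps\rho^2}2,
\end{equation}
and $G,\dot G,V\to0$ as $\tau\to-\infty$. The only constant solutions of \eqref{EF} are $(0,0)$ and
$$(G_*,V_*)=\Big(\frac{30}7,\frac67\Big).$$
The deviation $Z=(\xi,\eta,\zeta)=(G_*-G,\ \dot G,\ V-V_*)$ satisfies
\begin{equation}\label{lin}
\dot\xi=-\eta,\qquad\dot\eta=-b\eta-G(2\zeta-\xi),\qquad\dot\zeta=-\xi-5\zeta ,
\end{equation}
which we view as a linear system with coefficients $b$ and $G$. Where $G>0$, the function $\theta=\dot G/G$ satisfies
\begin{equation}\label{theta}
\dot\theta=\frac{\eps\rho^2}2\,\theta-H,\qquad H=\theta^2+(1-V)\theta+G+2V-6 .
\end{equation}

For $0\leq\eps<1$ let $(0,R_\eps)$ be the largest interval on which $g>0$ and $g'<0$. It is nonempty by Lemma \ref{local}. The following lemma is our substitute for Sturm's theory. (For the general use of invariant cones to obtain planar behavior, see \cite{San09}.)

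\begin{lemma}\label{cone}
Let $0\leq\eps<1$ and
$$\Gamma=\{(\xi,\eta,\zeta):\ 0\leq\xi\leq2\zeta,\ \ 0\leq\eta\leq14\zeta\}.$$
Then $Z\notin\Gamma\cup(-\Gamma)$ for $0<\rho<R_\eps$. In particular, all zeros of $\dot G$ in this interval are simple.
\end{lemma}

\begin{proof}
Put $f_1=\xi$, $f_2=2\zeta-\xi$, $f_3=\eta$, and $f_4=14\zeta-\eta$. By \eqref{lin},
\begin{align*}
-\dot f_1&=f_3,\qquad\quad -\dot f_2=-2f_2+f_4,\qquad\quad -\dot f_3=bf_3+Gf_2,\\
-\dot f_4&=bf_4+(14+G)f_1+(35-7b-G)(f_1+f_2).
\end{align*}
Since $g$ is decreasing we have $7V\geq G$, and so
$$35-7b-G=28+(7V-G)+\tfrac72\eps\rho^2>0 .$$
All off-diagonal coefficients of this system are therefore nonnegative. Hence, if the $f_i$ are all nonnegative (or all nonpositive) at some $\tau_0$, they remain so for $\tau<\tau_0$. In that case $\xi\zeta\geq0$ for all $\tau<\tau_0$, which is impossible since $\xi\zeta\to-G_*V_*$ as $\tau\to-\infty$.

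If $\dot G=\ddot G=0$ at some point, then $\eta=0$ and $\xi=2\zeta$ there, so that $Z\in\Gamma\cup(-\Gamma)$. This proves the last assertion.
\end{proof}

\section{The stationary profile}

In this section $\eps=0$. Our goal is to show that $g$ never vanishes and that $G$ oscillates forever. By \eqref{M}, $g'<0$ as long as $g>0$. Thus on $(0,R_0)$ the functions
$$\alpha=-\frac{\rho g'}g=2-\theta,\qquad\beta=\frac G\alpha,\qquad m=\frac GV$$
are positive, and $\alpha\beta=mV$. From \eqref{EF} and \eqref{theta} we obtain
\begin{equation}\label{LV}
\begin{aligned}
\dot\alpha&=\alpha(\alpha+\beta+V-5),&\qquad\dot\beta&=\beta(7-2\alpha-\beta-V),\\
\dot V&=V(m-5),&\dot m&=m(7-\alpha-m).
\end{aligned}
\end{equation}
The trapping region is cut out by two linear inequalities. There is little freedom in their coefficients. All decimals in the identities below are exact.

\begin{lemma}\label{trap}
Let $Y=\frac{32}{35}V$ and
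$$L=\beta+1.4\,\alpha+Y-7,\qquad K=m+0.848\,\alpha+0.12\,Y-7.24 .$$
Then $R_0=+\infty$, and $L<0$ and $K<0$ for all $\rho>0$.
\end{lemma}

\begin{proof}
Equation \eqref{ODE} gives $g=1-\rho^2/14+\rho^4/294+O(\rho^6)$. Hence, up to errors $O(\rho^4)$, we have $\alpha=V=\rho^2/7$ and $\beta=7-\rho^2/3$. It follows that
$$L=-\tfrac2{735}\rho^2+O(\rho^4),\qquad K=-0.24+O(\rho^2),$$
so both are negative for small $\rho$.

Using \eqref{LV} and $\alpha\beta=mV$ we find
$$\dot L=(\alpha-\beta)L+\frac V{35}\,(25m-3\beta+17\alpha-160).$$
The last bracket equals $25K-3L$, and thus
\begin{equation}\label{Ldot}
\dot L=\Big(\alpha-\beta-\frac{3V}{35}\Big)L+\frac57\,VK .
\end{equation}
Consequently $L$ stays negative as long as $K\leq0$. It is then enough to show that $\dot K<0$ at any point where $K=0$ and $L<0$.

At such a point $m=7.24-0.848\alpha-0.12Y$. Since $V=1.09375\,Y$, we get from \eqref{LV} that
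\begin{align*}
\dot K&=m(7-\alpha-m)+0.848(\alpha^2-5\alpha)+0.9275\,Y(m+\alpha)+0.12\,Y(m-5)\\
&=-1.7376-5.13696\,\alpha+7.8815\,Y+0.976896\,\alpha^2\\
&\qquad-0.0443\,\alpha Y-0.1401\,Y^2 .
\end{align*}
Similarly,
\begin{align*}
\alpha L&=mV+1.4\,\alpha^2+\alpha Y-7\alpha\\
&=-7\alpha+7.91875\,Y+1.4\,\alpha^2+0.0725\,\alpha Y-0.13125\,Y^2 .
\end{align*}
Writing $\alpha=2+r$ and $Y=1+s$, we arrive at
\begin{align*}
\dot K-0.963\,\alpha L&=-0.0009335+0.0047065\,r+0.00009625\,s\\
&\qquad-0.371304\,r^2-0.1141175\,rs-0.01370625\,s^2 .
\end{align*}
As $0.1141175^2<0.0131<4\cdot0.28\cdot0.0117$, the mixed term is at most $0.28r^2+0.0117s^2$. The right side is therefore bounded above by
$$-0.0009+(0.005|r|-0.09r^2)+(0.0001|s|-0.002s^2).$$
The two brackets are at most $0.00007$ and $0.000002$, respectively. Hence $\dot K<0.963\,\alpha L<0$, as required.

We have shown that $L,K<0$ on $(0,R_0)$. In particular $\alpha<5$, so $\rho^5g$ is increasing and $g$ cannot reach zero. Thus $R_0=+\infty$.
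\end{proof}

\begin{lemma}\label{osc}
For $\eps=0$ the function $\dot G$ has infinitely many zeros.
\end{lemma}

\begin{proof}
Suppose not. Then $G$ is eventually strictly monotone. By Lemma \ref{trap}, $\alpha<5$ and $\beta<7$, so $G$, $V$, and $\dot G=(2-\alpha)G$ are bounded. By \eqref{EF} so are all higher derivatives. Thus $G$ has a limit $\ell$ as $\tau\to+\infty$, while $V\to\ell/5$ and $\dot G,\ddot G\to0$. It follows that $\ell=0$ or $\ell=G_*$.

If $\ell=0$, then $G$ is eventually decreasing. Hence $\alpha>2$ for large $\tau$, and $\beta=G/\alpha$ and $V$ tend to zero. Now \eqref{Ldot} gives $\dot L\leq L<0$ for large $\tau$. Thus $L\to-\infty$, which contradicts $L>-7$.

If $\ell=G_*$, the coefficients of \eqref{lin} converge: $b\to\frac17$ and $G\to\frac{30}7$. The limiting system has the characteristic polynomial
$$\mu^3+\tfrac{36}7\mu^2+5\mu+30,$$
and a root $\mu$ has the eigenvector $e_\mu=(-\mu-5,\ \mu(\mu+5),\ 1)$. The polynomial is negative at $-6$ and positive at $-5$, so it has a root $\mu_0\in(-6,-5)$. The other two roots have sum in $(-\frac17,\frac67)$ and product greater than $5$. They are therefore nonreal, with real part greater than $\mu_0$.

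By Lemma \ref{cone}, $Z\neq0$. Along some sequence $\tau_j\to+\infty$ the functions $Z(\tau_j+\cdot)/|Z(\tau_j)|$ converge locally uniformly to a nonzero solution of the limiting system. Its first component does not change sign on $\R$, because $G$ tends to $G_*$ monotonically. Hence it contains no oscillating mode, and $Z(\tau_j)/|Z(\tau_j)|$ tends to a nonzero multiple of $e_{\mu_0}$. But $e_{\mu_0}\in(0,1)\times(0,6)\times\{1\}$ is an interior point of $\Gamma$. This contradicts Lemma \ref{cone}.
\end{proof}

\section{Proof of Theorem \ref{precise}}\label{sec4}

We say that a solution of \eqref{ODE} {\it has tail} $c>0$ if it exists and is positive on $[0,\infty)$, and
\begin{equation}\label{tail}
G=c+O(\rho^{-2}),\qquad\dot G=O(\rho^{-2}),\qquad V=\frac c5+O(\rho^{-2})\qquad{\rm as~}\rho\to\infty .
\end{equation}
For a positive global solution, \eqref{tail} holds with some $c>0$ as soon as $\theta=O(\rho^{-2})$. Indeed, $\theta$ is the derivative of $\log G$ in $\tau$, and $V(\tau)=\int_{-\infty}^\tau e^{-5(\tau-s)}G(s)ds$. We shall find a backward and a forward solution with the same tail.

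\begin{lemma}\label{decay}
If $0<\eps<1$ and $R_\eps=+\infty$, then the solution of \eqref{ODE} has a tail $c>0$.
\end{lemma}

\begin{proof}
Here $0<v\leq\rho/7$, so $-\rho\leq(\log M)'\leq-\eps\rho/4$ for large $\rho$. Hence
\begin{equation}\label{Mtail}
\frac1{C\rho}\leq\frac1{M(\rho)}\int_\rho^\infty Md\sigma\leq\frac4{\eps\rho}\qquad{\rm for~large~}\rho .
\end{equation}
By \eqref{M}, $Mg'$ has a limit at infinity. The limit is zero, for otherwise $g'\to-\infty$. Thus
$$-g'(\rho)=\frac1{M(\rho)}\int_\rho^\infty Mg(\eps-g)d\sigma .$$
Since $g'<0$, this shows that $g(\infty)<\eps$. If $g(\infty)$ were positive, \eqref{Mtail} would give $-g'\geq1/(C\rho)$, which is not integrable. So $g\to0$, and $G$ and $V$ are $o(\rho^2)$. The upper bound in \eqref{Mtail} gives $-g'\leq4g/\rho$ for large $\rho$, so $\theta=2+\rho g'/g$ is bounded.

We may therefore integrate \eqref{theta} from infinity:
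$$\theta(\rho)=\int_\rho^\infty e^{-\eps(\sigma^2-\rho^2)/4}\,H(\sigma)\frac{d\sigma}\sigma,\qquad |H|\leq C(1+G+V).$$
From $H=o(\rho^2)$ we get $\theta\to0$. This implies that $G$ and $V$ are $O(\rho)$, and hence $\theta=O(\rho^{-1})$. Then $G$ and $V$ are bounded, and finally $\theta=O(\rho^{-2})$.
\end{proof}

\begin{lemma}\label{backward}
There are arbitrarily small $\eps>0$ for which the solution of \eqref{ODE} has a tail $c\in(0,G_*]$.
\end{lemma}

\begin{proof}
For $0<\eps<1$ let $N(\eps)$ be the number of zeros of $\rho^{-2}\dot G=2g+\rho g'$ in $(0,R_\eps)$. By Lemma \ref{cone} they are simple, and the same is true for $\eps=0$. Thus Lemmas \ref{local}, \ref{trap}, and \ref{osc} yield
\begin{equation}\label{Ninfty}
N(\eps)\to+\infty\qquad{\rm as~}\eps\to0^+ .
\end{equation}
Suppose that no $\eps$ in some interval $(0,\eps_1)$, $\eps_1<1$, has the required property. We claim that the integer part of $N/2$ is then finite and constant near each $\eps_0\in(0,\eps_1)$. It is then constant on $(0,\eps_1)$, contrary to \eqref{Ninfty}.

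\smallskip
{\it Case 1: $R=R_{\eps_0}<+\infty$.} The solution extends beyond $R$, and either $g(R)=0$, or $g(R)>0=g'(R)$. Note that each of $g$ and $g-\eps_0$ solves a linear homogeneous equation of second order, and so has no double zero. In the first situation this gives $g'(R)<0$. In the second it gives $g''(R)=g(R)(\eps_0-g(R))\neq0$. Thus exactly one of $g$ and $g'$ vanishes at $R$, and its zero is simple. By Lemma \ref{local}, $R_\eps$ is continuous at $\eps_0$. The function $2g+\rho g'$ is nonzero at $0$ and at $R$, and it has only simple zeros in between. Hence $N$ is finite and constant near $\eps_0$.

\smallskip
{\it Case 2: $R_{\eps_0}=+\infty$.} By Lemma \ref{decay} and our assumption, the solution has a tail $c=G_*+2\delta$ with $\delta>0$. Fix $A>0$ with $A^2\delta>6G_*$. Then fix $\rho_0$ so large that $\eps_0\rho_0^2/2-1>A$ and
\begin{equation}\label{above}
G>G_*+\delta,\qquad V>V_*
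\end{equation}
for $\rho\geq\rho_0$. In this range $\dot G>0$. For if $\dot G\leq0$ at one point, then \eqref{EF} gives $\ddot G\leq-G_*\delta$ from that point on, and $G$ could not stay positive. Since $\dot G>0$ also near $\rho=0$, the number $N(\eps_0)$ is finite and even.

Now let $\eps$ be close to $\eps_0$. Then $R_\eps>\rho_0$, and $\dot G$ has $N(\eps_0)$ zeros in $(0,\rho_0)$. Also, \eqref{above} and $\dot G>0$ hold at $\rho_0$, and $-b>A$ on $[\rho_0,R_\eps)$. Suppose that $\dot G$ has a first zero $\rho_1\in(\rho_0,R_\eps)$, so that $G(\rho_1)>G_*+\delta$. As long as $G\geq G_*$ the inequality $V>V_*$ persists, and hence $G+2V-6>0$. Thus, beyond $\rho_1$ and as long as $G\geq G_*$, we have $\dot G<0$ and $\ddot G\leq A\dot G$. Integrating, we see that $\dot G\leq-A\delta$ if and when $G$ reaches $G_*$. This inequality then persists up to $R_\eps$, because together with $0<G\leq G_*$ it implies
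$$\ddot G\leq-A^2\delta+6G_*<0 .$$
So $\dot G$ has no zero in $(\rho_1,R_\eps)$. We conclude that $N(\eps)$ equals $N(\eps_0)$ or $N(\eps_0)+1$. As $N(\eps_0)$ is even, the claim follows.
\end{proof}

\begin{lemma}\label{forward}
For each $c\in(0,G_*]$ there is an $\eps<0$ for which the solution of \eqref{ODE} has tail $c$.
\end{lemma}

\begin{proof}
For $\eps\leq0$ let $(0,r_\eps)$ be the largest interval on which $0<G<G_*$. On it $g\leq1$ by \eqref{M}. On this interval, and at $r_\eps$ if $r_\eps<+\infty$, we have $0<V<V_*$ and hence $G+2V-6<0$. By \eqref{EF}, $\dot G$ cannot have a first zero there, so $\dot G>0$. Thus either $r_\eps=+\infty$, or $G$ crosses the level $G_*$ transversally at $r_\eps$. By Lemma \ref{osc}, $r_0<+\infty$. Therefore the set
$$O=\{\eps<0:\ r_\eps<+\infty\}$$
is open and nonempty.

For $\eps<0$ and $\rho<r_\eps$, equation \eqref{theta} gives $\dot\theta\leq6-\theta^2-|\eps|\rho^2\theta/2$. The function $\bar\theta=16/(|\eps|\rho^2)$ is a strict supersolution, because $-2\bar\theta>-2-\bar\theta^2$, and it exceeds $\theta$ near $\rho=0$. Hence
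\begin{equation}\label{thetaf}
0<\theta<\frac{16}{|\eps|\rho^2}\qquad{\rm on~}(0,r_\eps).
\end{equation}
Let $\widehat G_\eps$ be equal to $G$ on $(0,r_\eps)$ and to $G_*$ afterwards. For fixed $\rho$ it depends continuously on $\eps$, by transversality. By \eqref{thetaf}, its limit $c(\eps)$ at infinity satisfies
$$\widehat G_\eps(\rho)\leq c(\eps)\leq\widehat G_\eps(\rho)\exp\Big(\frac8{|\eps|\rho^2}\Big)\qquad{\rm for~all~}\rho>0 .$$
It follows that $c(\eps)$ is continuous on $(-\infty,0)$. Taking $\rho=|\eps|^{-1/2}$ and using $\widehat G_\eps\leq\rho^2$, we also get $c(\eps)\leq e^8/|\eps|$.

Since $c(\eps)=G_*$ on $O$, the number $\eps_*=\inf O$ is finite and $c(\eps_*)=G_*$. Thus $c(\eps)$ takes every value in $(0,G_*]$ on the interval $(-\infty,\eps_*]$. On this interval $r_\eps=+\infty$, and by \eqref{thetaf} the solution has tail $c(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
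Let $\eps_+>0$ and $c$ be given by Lemma \ref{backward}, and let $\eps_-<0$ be given by Lemma \ref{forward} for the same $c$. Define $(u,p)$ by Lemma \ref{ansatz}, with this $c$ in \eqref{UP}, using $\eps=\eps_+$ for $t<T$ and $\eps=\eps_-$ for $t>T$. This is a smooth solution of \eqref{NSE} for $t\neq T$. For $t<T$ it has the form \eqref{LS} with $a=\frac12$ and profile $\eps_+^{-1/2}U(\eps_+^{-1/2}y)$, where $U$ is as in \eqref{UP}. The $y_1$-derivative of the first component of this profile at the origin is $-1/\eps_+$, and $\eps_+$ can be taken arbitrarily small.

By Lemma \ref{local} and \eqref{tail}, for both values of $\eps$ we have
$$g+\frac v\rho+|v'|+|P|\leq\frac C{1+\rho^2},\qquad |g'|\leq\frac C{(1+\rho)^3}.$$
These estimates give \eqref{bounds}. For $x'\neq0$ we can write
$$u(x,t)=\frac1{|x'|^2}\Big(-x_1\,G(\lambda|x'|),\ \ x'\,V(\lambda|x'|),\ \ 0\Big),$$
with $G$ and $V$ regarded as functions of $\rho$. As $t\to T$ from either side, $\lambda\to+\infty$. By \eqref{tail}, $u$ then converges for $x'\neq0$, together with its spatial gradient, to
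$$u(x,T):=\frac c{|x'|^2}\Big(-x_1,\ \frac{x'}5,\ 0\Big).$$
On bounded sets, \eqref{bounds} gives $|u|+|p|\leq C|x'|^{-2}$ and $|\nabla u|\leq C|x'|^{-3}$, uniformly in $t$. The function $|x'|^{-s}$ is locally integrable for $s<7$. Hence (ii) follows by dominated convergence.

For the same reason $|u|^3$, $|p||u|$, and $|\nabla u|^2$ are locally integrable in $\R^n\times\R$. The equations and the energy equality hold classically for $t\neq T$. Multiply them by a test function and integrate by parts over $\{|t-T|>\delta\}$. By (ii), the boundary terms at $t=T\pm\delta$ cancel as $\delta\to0$. This proves (iii).

Finally, $u$ is bounded near every point where $d>0$. On the other hand,
$$u_1(x_1,0,x'',t)=-\frac{x_1}{\eps_+(T-t)},\qquad t<T,$$
is unbounded near every point where $d=0$. This proves (iv).
\end{proof}

\section{Proof of Theorem \ref{Liouville}}\label{sec5}

Let $(U,P)$ be as in Theorem \ref{Liouville}, and put
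$$W=U+\frac y2,\qquad\Pi=\frac12|U|^2+P+\frac12\,y\cdot U,\qquad\Omega_{ji}=\partial_jU_i-\partial_iU_j .$$
With summation over repeated indices, \eqref{SNSE} reads $\partial_i\Pi+W_j\Omega_{ji}=\Delta U_i$. Multiplying by $W_i$ gives $W\cdot\nabla\Pi=W\cdot\Delta U$. Taking the divergence then gives the identity used in \cite{NRS96,Tsai98}:
\begin{equation}\label{head}
\Delta\Pi-W\cdot\nabla\Pi=\tfrac12|\Omega|^2 .
\end{equation}
We shall integrate \eqref{head} against a positive solution of the adjoint equation, obtained from principal eigenfunctions on balls. This device is due to Pineau and Vicol \cite{PV26}, who used it for $n=3$ and $U=O(|y|^{-1})$. The point of the next lemma is that \eqref{sublinear} already makes the weight decay.

\begin{lemma}\label{weight}
There is a smooth function $w>0$ with $\Delta w+\dive(wW)=0$ in $\R^n$ such that the $L^3(B_1(y))$ norms of $w$, $wW$, and $\nabla w$ decay faster than any power of $|y|$.
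\end{lemma}

\begin{proof}
For $R\geq1$ let $\Lambda_R$ and $w_R>0$ be the principal Dirichlet eigenvalue and eigenfunction,
$$-\Delta w_R-\dive(w_RW)=\Lambda_Rw_R\quad{\rm in~}B_R,\qquad w_R(0)=1 .$$
The adjoint operator $-\Delta+W\cdot\nabla$ satisfies the maximum principle, so $\Lambda_R$ is positive. It is also decreasing in $R$ (see \cite{BNV94}). By Harnack's inequality and interior estimates, $w_R$ converges in $C^2_{\rm loc}$ along a sequence $R\to\infty$ to a smooth $w>0$ with $-\Delta w-\dive(wW)=\Lambda w$, where $\Lambda=\lim\Lambda_R$.

Fix $s\geq2$. Put $f=w_R^{s/2}$, extended by zero, and $\varphi=\langle y\rangle^k$. We multiply the equation by $s\varphi w_R^{s-1}$, integrate by parts, and use $\dive W=n/2$ to obtain
$$\frac{4(s-1)}s\int\varphi|\nabla f|^2+\int\Big(\frac y2\cdot\nabla\varphi-\Delta\varphi-\kappa\varphi\Big)f^2\leq\int|U||\nabla\varphi|f^2,$$
where $\kappa=(s-1)n/2+s\Lambda_1$. Let $k\geq2\kappa+6$. Then the bracket is at least $2\varphi$ outside a fixed ball, and $4(s-1)/s\geq2$. On a unit cube $Q$ with center $y_Q$, the inequalities of H\"older and Sobolev give
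$$\int_Q|U||\nabla\varphi|f^2\leq C(n,k)\,\frac{\norm{U}_{L^{n/2}(Q)}}{\langle y_Q\rangle}\int_Q\varphi\,(|\nabla f|^2+f^2).$$
By \eqref{sublinear} the factor in front of the last integral is at most $1$ when $|y_Q|$ is large. Summing over a tiling of $\R^n$, we find a radius $R_1$, independent of $R$, such that
$$\int\varphi f^2\leq C\int_{B_{R_1}}f^2 .$$
The right side stays bounded as $R\to\infty$. Thus $\int\langle y\rangle^kw^s<+\infty$ for all $s\geq2$ and all $k$.

Since $q>3$ and $\norm{W}_{L^q(B_1(y))}\leq C\langle y\rangle$, the asserted decay of $w$ and $wW$ follows from H\"older's inequality. The decay of $\nabla w$ then follows from the interior $W^{1,3}$ estimate for $-\Delta w=\dive(wW)+\Lambda w$. We may now integrate this equation over $\R^n$ to get $\Lambda\int w=0$. Hence $\Lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liouville}]
We first check that $\norm{\Pi}_{L^{3/2}(B_R)}$ grows at most polynomially in $R$. By \eqref{sublinear} this is true of $\norm{U}_{L^3(B_R)}$, so only $P$ needs attention. For $R\geq1$ let
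$$P_R=\partial_i\partial_j(-\Delta)^{-1}(\chi_{B_{2R}}U_iU_j).$$
By the Calder\'on--Zygmund theorem, $\norm{P_R}_{L^{3/2}(\R^n)}\leq C\norm{U}^2_{L^3(B_{2R})}$. The function $h=P-P_R$ is harmonic in $B_{2R}$. Hence $h=\psi*P-\psi*P_R$ in $B_R$, where $\psi\in C_0^\infty(B_1)$ is radial with integral one. By \eqref{SNSE},
$$\nabla P=\Delta U+\frac{n-1}2\,U-\partial_j(W_jU).$$
Moving all derivatives onto $\psi$, we see that $|h(0)|$ and $\sup_{B_R}|\nabla h|$ are bounded by a power of $R$. This proves the polynomial bound.

Now let $\phi_R(y)=\phi(y/R)$, where $\phi\in C_0^\infty(B_2)$ is nonnegative and equal to one on $B_1$. By \eqref{head} and Lemma \ref{weight},
$$\frac12\int|\Omega|^2w\,\phi_R\,dy=\int\Pi\,\big(2\nabla w\cdot\nabla\phi_R+w\Delta\phi_R+wW\cdot\nabla\phi_R\big)dy .$$
The integrand on the right is supported in $B_{2R}\setminus B_R$, so by H\"older's inequality the right side tends to zero as $R\to\infty$. Therefore $\Omega\equiv0$. Since also $\dive U=0$, the field $U$ is harmonic. The mean value property and \eqref{sublinear} give $|U(y)|=o(|y|)$, and so $U$ is constant.
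\end{proof}

\end{document}
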